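# Efficient Inference on Latent Space Network Models Down to Logarithmic Degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** An analysis based on a latent space network model often ends with a statement about a covariate effect, the geometry of the latent space, or a regression adjusted for latent positions. With $n$ nodes and expected degrees of order $d$, the information bound for such quantities is of order $(nd)^{-1/2}$, while estimating the positions typically creates a bias of order $1/d$. We remove this bias to all orders by multiplying the edge residuals by random complex numbers before refitting. The estimator is computable in polynomial time. Whenever $d/\log n\to\infty$, it is asymptotically normal with the Cramér–Rao variance for every regular, nondegenerate analytic function of the parameters. The theory covers inner product, Euclidean distance and hyperbolic models with edge covariates. The order $\log n$ cannot be lowered for this class of targets: if $d=o(\log n)$, then already in the inner product model, the variance of the latent positions and latent-adjusted regression coefficients cannot be estimated at any polynomial rate.

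**Keywords:** latent space models, sparse networks, incidental parameters, efficiency.

## 1. Introduction

Friendships, trade flows, coauthorships and connections between brain regions are all recorded as networks. We consider an undirected network on $n$ nodes without self-loops. The edge variable $A_{ij}$ may be binary, a count or a real weight.

A latent space model explains the edges by unobserved node positions. For binary edges, a standard form is
$$\operatorname{logit}P(A_{ij}=1)=\log\rho+\gamma^\top X_{ij}+\kappa_{ij}.\tag{1}$$
Here $X_{ij}$ are observed covariates, and $\rho=\rho_n\in(0,1]$ sets the order $d=n\rho$ of the expected degrees. Three choices of $\kappa_{ij}$ are in wide use.

- **(a) The inner product model**, $\kappa_{ij}=z_i^\top z_j+\alpha_i+\alpha_j$ with $z_i\in\mathbb R^r$ (Ma, Ma and Yuan, 2020).
- **(b) The Euclidean distance model**, $\kappa_{ij}=b-|z_i-z_j|$ (Hoff, Raftery and Handcock, 2002).
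- **(c) The hyperbolic model**, $\kappa_{ij}=b-e^{\lambda}\operatorname{dist}(z_i,z_j)$ with $z_i\in\mathbb H^r$ and $r\ge2$. Its curvature $-e^{-2\lambda}$ is unknown (Krioukov et al., 2010; Li, Xu and Zhu, 2023).

Distribution theory for these models has mainly concerned a fixed number of nodes under an inner product kernel. Athreya et al. (2018) and Xie and Xu (2023) treat the linear link. Our starting point is Li, Wu, Cui, Xu and Zhu (2023), who prove uniform consistency and nodewise asymptotic normality of the maximum likelihood estimator in model (a) without covariates, for degrees as small as $n^{\varepsilon}$. Tian, Sun and He (2026) remove their eigengap condition and connect the estimator to practical algorithms. For distance models, Shalizi and Asta (2017) and Li, Xu and Zhu (2023) establish consistency, and Lubold, Chandrasekhar and McCormick (2023) test the type of geometry.

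Many questions that motivate an analysis involve all nodes at once. One wants the effect of a covariate after allowing for latent homophily, the curvature, or the effect of a treatment after adjusting for latent positions. Li, Wu, Cui, Xu and Zhu name edge covariates and network-assisted prediction among their open directions.

The obstacle is the incidental parameter problem of Neyman and Scott (1948). Each position is estimated with variance of order $1/d$, so a nonlinear function of all positions typically has bias of order $1/d$. Its standard error is only $(nd)^{-1/2}$. Correcting the leading bias suffices in dense networks (Graham, 2017; Yan et al., 2019; Chen, Fernández-Val and Weidner, 2021). Graham's conditioning argument handles sparse networks, but it eliminates only additive node effects. Root-$n$ theory for regression on network-derived covariates has relied on sufficient density, leading-order corrections, or special covariates such as subgraph counts (Nath, Warren and Paul, 2022; Li, Chakraborty and Lunde, 2025; Zhang, Ye and Huang, 2026). A correction of any fixed order, such as that of Bonhomme, Jochmans and Weidner (2024), leaves a remainder that is a power of $1/d$. It therefore calls for degrees that grow polynomially in $n$.

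This paper determines the order of degree at which the problem can be solved in general. It makes three contributions.

1. We construct one estimator for all regular analytic targets, including covariate effects, curvature, link probabilities and latent-adjusted regression coefficients. It is asymptotically normal and efficient whenever $d/\log n\to\infty$. The kernel need not have low rank, and no distribution is specified for the positions.
2. We show that the entire procedure, including initialization, runs in polynomial time for a general kernel. We verify all assumptions for models (a)–(c).
3. We show that, in model (a) with $d=o(\log n)$, a broad class of these targets cannot be estimated at any polynomial rate.

Section 2 presents the method and the general theory. Section 3 treats the three models and the lower bound, and Section 4 discusses limitations. All proofs are in the Supplementary Material that follows.

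## 2. Efficient Inference via Complex Multipliers

### 2.1 Problem Setup

Let $e=\{i,j\}$ range over the $N=n(n-1)/2$ dyads. The parameter is
$$\theta=(\theta_0,\theta_1,\dots,\theta_n)=(\beta,\phi_1,\dots,\phi_n),$$
where $\beta\in\mathbb R^q$ is common to all nodes and $\phi_i\in\mathbb R^p$ belongs to node $i$. The dimensions $p,q$ are fixed. The true value $\theta^*$ is nonrandom and may change with $n$. We suppose that
$$\mathbb EA_e=\rho\,m_e(\theta^*),\qquad \operatorname{Var}A_e=\rho\,v_e(\theta^*).$$
The known functions $m_e,v_e$ depend on $\theta$ only through $(\beta,\phi_i,\phi_j)$. They may vary with $e$ and $n$, so they absorb any covariates. We treat $\rho$ as given. In (1), only its order matters, since a constant factor can be moved into $\alpha_i$ or $b$.

Write $|\cdot|$ for the Euclidean norm of a real or complex vector. With $\nu_0=1$ and $\nu_i=1/n$ for $i\ge1$, put
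$$\langle h,h'\rangle=\sum_{i=0}^n\nu_ih_i^\top h_i',\quad \|h\|_1=\sum_i\nu_i|h_i|,\quad\|h\|_2^2=\sum_i\nu_i|h_i|^2,\quad\|h\|_\infty=\max_i|h_i|.$$
The symbol $\partial$ denotes ordinary derivatives. The gradient for $\langle\cdot,\cdot\rangle$ is $\nabla f=(\partial_\beta f,n\partial_{\phi_1}f,\dots,n\partial_{\phi_n}f)$. Positive constants $c,C$ do not depend on $n$ and may change from line to line.

Positions are identified only up to a symmetry. Let $G$ be a fixed Lie group acting smoothly on $\mathbb R^p$, and write $g\theta=(\beta,g\phi_1,\dots,g\phi_n)$. We suppose that every $m_e$ and $v_e$ is invariant under $G$. Let $u\mapsto g_u$ be exponential coordinates on $G$, and let $V_l(\theta)=\partial_{u_l}g_u\theta|_{u=0}$. Define the operators
$$\mathcal I_\theta h=\frac1N\sum_e\frac{\langle\nabla m_e,h\rangle}{v_e}\nabla m_e,\qquad \mathcal P_\theta h=\sum_l\langle V_l,h\rangle V_l,\qquad J_\theta=\mathcal I_\theta+\mathcal P_\theta .$$
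If the edges follow a natural exponential family, then $N\rho\,\mathcal I_\theta$ is the Fisher information. The term $\mathcal P_\theta$ fills its null space, in the spirit of the Lagrange adjustment of Li, Wu, Cui, Xu and Zhu (2023).

### 2.2 Assumptions

Fix a compact set $G_0\subset G$ containing the identity. We call the elements of $\mathcal O=G_0\theta^*$ *versions* of the true parameter. The following are assumed for all large $n$, with known constants $M_0\le M_1$ and some constant $M$.

**I.** The $A_e$ are independent, $v_e(\theta^*)\ge1/M$, and $\mathbb E|A_e|^k\le k!M^k\rho$ for all integers $k\ge1$.

**II.** We have $\|\theta^*\|_\infty\le M_0$, and $\|\theta\|_\infty\le M_1$ on $\mathcal O$.

**III.** There are known functions $s_e(\theta)\in[0,1]$ on $\Xi=\{\|\theta\|_\infty\le M_1+1\}$ with the following properties.

- On $\Xi$, the functions $m_e,v_e,s_e$ are bounded by $M$ and are $M$-Lipschitz in $(\beta,\phi_i,\phi_j)$.
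- For $\theta\in\Xi$, the function $m_e$ extends holomorphically to the complex ball $\|\theta'-\theta\|_\infty<s_e(\theta)$, and $|\partial m_e|\le M$ there.
- On $\mathcal O$ every $s_e$ is positive, and $\sup_{\theta\in\mathcal O}\max_i\#\{j:s_{ij}(\theta)\le x_n\}=o(n)$ whenever $x_n\to0$.

**IV.** For $\theta\in\mathcal O$, the $V_l(\theta)$ are linearly independent, and $\langle h,J_\theta h\rangle\ge\|h\|_2^2/M$ for all real $h$.

**V.** Let $D(\theta)=N^{-1}\sum_e\{m_e(\theta)-m_e(\theta^*)\}^2$.

- (i) If $\|\theta\|_\infty\le M_0$, then $\min_{\theta'\in\mathcal O}\|\theta-\theta'\|_2^2\le MD(\theta)$.
- (ii) For $\theta\in\mathcal O$, every node $i$ and $|\phi|\le M_1$,
$$|\phi-\phi_i|\le\frac Mn\sum_{j\ne i}|m_{ij}(\beta,\phi,\phi_j)-m_{ij}(\beta,\phi_i,\phi_j)|.$$

Assumption I covers Bernoulli and Poisson edges, and Gaussian edges when $\rho=1$. Assumption III asks for an analytic kernel but allows a few dyads to lie near a singularity. This is needed because a distance is not differentiable at $z_i=z_j$. Assumptions IV and V express local and global identifiability modulo $G$. No eigengap is required.

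A *target* is a real $G$-invariant function $T=T_n(\theta)$. We call it *regular*, with envelope $a=(a_0,\dots,a_n)\neq0$, if for each $\theta\in\mathcal O$ it extends holomorphically to $\|\theta'-\theta\|_\infty<1/M$ and satisfies $|[\nabla T]_i|\le a_i$ there. It is *nondegenerate* if also $\|\nabla T(\theta^*)\|_2\ge c\|a\|_2$. The natural scale of $T$ is
$$\bar\sigma=\|a\|_2/\sqrt{nd}.$$

- For a coordinate of $\beta$, take $a=(1,0,\dots,0)$. Then $\bar\sigma=(nd)^{-1/2}$.
- For a scaled link probability $m_{12}$ with $s_{12}\ge c$, take $a=(C,Cn,Cn,0,\dots,0)$. Then $\bar\sigma\asymp d^{-1/2}$.
- For an invariant analytic function of empirical moments of the positions and of bounded node attributes, take all $a_i=C$. Then $\bar\sigma\asymp(nd)^{-1/2}$.

Evaluating at $\theta^*$, define
$$\psi_e=\frac{\langle\nabla m_e,J^{-1}\nabla T\rangle}{N\rho\,v_e},\qquad\sigma^2=\frac{\langle\nabla T,J^{-1}\nabla T\rangle}{N\rho}.\tag{2}$$
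By invariance, $\nabla T$ and all $\nabla m_e$ are orthogonal to the $V_l$, so $\mathcal IJ^{-1}\nabla T=\nabla T$. It follows that $(\psi_e)$ uniquely minimizes $\rho\sum_ev_ec_e^2$ subject to $\rho\sum_ec_e\nabla m_e=\nabla T$, with minimum $\sigma^2$. This problem is unchanged by $\theta\mapsto g\theta$, so (2) takes the same values at every version. For exponential family edges, $\sigma^2$ is the Cramér–Rao bound for $T$ when all $np+q$ parameters are unknown.

### 2.3 Theoretical Analysis via Complex Multipliers

The procedure has three steps.

**Step 1: a pilot.** Let $\sqrt{\log n/d}\le\epsilon=\epsilon_n\to0$. A *pilot of accuracy $\epsilon$* consists of a random set $\mathcal E_0$ of dyads, independent of $A$, and an estimator $\tilde\theta$ computed from $\mathcal E_0$ and $(A_e)_{e\in\mathcal E_0}$. With probability tending to one, each node must lie in at most $\epsilon n$ dyads of $\mathcal E_0$, and $\|\tilde\theta-\theta^\circ\|_\infty\le\epsilon$ must hold for some $\theta^\circ\in\mathcal O$. The accuracy may tend to zero arbitrarily slowly.

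**Theorem 2.1 (Polynomial-Time Pilot).** *Suppose that Assumptions I–V hold and $d/\log n\to\infty$. Let $\eta=1/\min\{\log\log n,\log(d/\log n)\}$. A pilot of accuracy $\eta^{1/3}$ can be computed with $n^{o(1)}$ eigendecompositions and linear programs of dimension $n^{1+o(1)}$, together with $n^{2+o(1)}$ arithmetic operations and kernel evaluations.*

**Step 2: refitting.** Put $\delta=\sqrt\epsilon$ and retain the dyads $\mathcal E=\{e\notin\mathcal E_0:s_e(\tilde\theta)\ge\delta\}$. For $y\in\mathbb C^{\mathcal E}$ and complex $h$, define
$$w_e=\frac{\nabla m_e(\tilde\theta)}{N\rho\,v_e(\tilde\theta)},\qquad Wy=\sum_{e\in\mathcal E}y_ew_e,\qquad S(h)=\sum_{e\in\mathcal E}\rho\{m_e(\tilde\theta+h)-m_e(\tilde\theta)\}w_e+\mathcal P_{\tilde\theta}h .$$
Let $\tilde J=S'(0)$. We solve $S(h)=Wy$ by iterating
$$h\leftarrow h+\tilde J^{-1}\{Wy-S(h)\}\tag{3}$$
from $h=0$, and call the limit $h(y)$. At the residuals $Y_e=A_e-\rho m_e(\tilde\theta)$, this is the score equation with weights frozen at the pilot. Set $\hat\theta=\tilde\theta+h(Y)$. Any estimator that is undefined is set to zero, an event whose probability will tend to zero.

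**Theorem 2.2 (Uniform and Average Consistency).** *Suppose that Assumptions I–IV hold, $d/\log n\to\infty$, and any pilot is used. There is a random $g\in G$ such that*
$$\|\hat\theta-g\theta^*\|_\infty=O_p\big(\sqrt{\log n/d}\big),\qquad\|\hat\theta-g\theta^*\|_2^2=O_p(1/d).$$

**Step 3: removing the bias.** Let $\Psi(y)=T(\tilde\theta+h(y))$, so that the plug-in estimator is $\Psi(Y)$. Conditionally on the pilot, the true value of the target turns out to be $\Psi(\mathbb EY)$. Consider the Taylor series of $\Psi$. A monomial in distinct residuals is unbiased for the same monomial in their means. All bias therefore comes from monomials in which a dyad is repeated.

These monomials can be removed without computing them. Let $U$ have density $(1+\cos u)/(2\pi)$ on $[-\pi,\pi]$, and put $\omega=2\exp(\mathrm iU)$. Then
$$|\omega|=2,\qquad\mathbb E\omega=1,\qquad\mathbb E\omega^k=0\ \text{ for all }k\ge2,\qquad\operatorname{Var}(\operatorname{Re}\omega)=1.\tag{4}$$
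Draw independent copies $\omega_e^{(1)},\dots,\omega_e^{(B)}$ for every dyad. With $\circ$ denoting the entrywise product, define
$$\hat T=\frac1B\sum_{l=1}^B\operatorname{Re}\Psi(\omega^{(l)}\circ Y),\qquad\hat\sigma^2=\frac{\langle\nabla T(\tilde\theta),\tilde J^{-1}\nabla T(\tilde\theta)\rangle}{N\rho}.$$
Thus we multiply the residuals by random complex numbers, refit, and average the real parts. The same $B$ refits serve every target.

**Theorem 2.3 (Asymptotic Distribution and Efficiency).** *Under the conditions of Theorem 2.2, let $T$ be regular and $1\le B=B_n\le n$. With $\bar\omega_e=B^{-1}\sum_l\operatorname{Re}\omega^{(l)}_e$,*
$$\hat T-T(\theta^*)=\sum_e\bar\omega_e\psi_e(A_e-\mathbb EA_e)+o_p(\bar\sigma)=O_p(\bar\sigma).\tag{5}$$
*If $T$ is nondegenerate, then $\sigma\asymp\bar\sigma$, $\hat\sigma/\sigma\to1$ in probability, and*
$$\frac{\hat T-T(\theta^*)}{\hat\sigma\sqrt{1+1/B}}\ \xrightarrow{d}\ \mathcal N(0,1).$$
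*In particular, if $B\to\infty$, the asymptotic variance is the bound $\sigma^2$.*

**Remark 2.1.** A single refit already removes the bias, at the price of doubling the variance. Each refit needs only $O(\log n)$ iterations of (3), all with the same matrix $\tilde J^{-1}$. Linear combinations of regular targets are regular, so joint limits follow from the Cramér–Wold device.

**Remark 2.2.** Debiasing by U-statistics around a pilot underlies higher-order influence functions (Robins et al., 2008) and higher-order orthogonality (Bonhomme, Jochmans and Weidner, 2024). Iterated corrections are studied by Koltchinskii and Zhilova (2021) and Dhaene and Weidner (2023). Complex noise was used to undo normal measurement error by Stefanski (1989) and Novick and Stefanski (2002), and multiplying residuals is the idea of the wild bootstrap (Wu, 1986). The multipliers (4) act at all orders at once. They need neither higher derivatives nor the distribution of the edges.

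## 3. Specific Models and the Limit of Sparsity

### 3.1 Results for Inner Product, Euclidean and Hyperbolic Models

Let $X_{ij}=x(t_i,t_j)$, where the observed attributes $t_i$ lie in a compact metric space $\mathcal T$ and $x$ is continuous and symmetric. Without covariates, take $\mathcal T$ to be a point. We give $\mathbb H^r$ the coordinates $z\in\mathbb R^r$ in which
$$\cosh\operatorname{dist}(z,z')=\sqrt{1+|z|^2}\sqrt{1+|z'|^2}-z^\top z'.$$
The common parameter $\beta$ is $\gamma$ in (a), $(\gamma,b)$ in (b), and $(\gamma,b,\lambda)$ in (c).

**Theorem 3.1 (Validity of the Assumptions).** *Consider model (1) with independent edges and $\|\theta^*\|_\infty\le M_0$. Suppose that:*

1. *The empirical law of $(t_i,\phi_i^*)$ converges weakly to a law $F$ whose support is a product $\mathcal T\times\mathcal S$.*
2. *For no $u\ne0$ is $u^\top x(t,t')$ additive, that is, of the form $f(t)+f'(t')$.*
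3. *In (a), the covariance of $z$ under $F$ is nonsingular. In (b) and (c), the $z_i^*$ are distinct, the law of $z$ has no atoms, and $\mathcal S$ has nonempty interior.*

*Then Assumptions I–V hold, with $M_1$ determined by $M_0$.*

The attributes may be dependent on the positions, since only overlap is required. The second condition holds, for example, for a same-group indicator or an absolute age difference. Combining Theorems 2.1, 2.3 and 3.1 gives two corollaries.

**Corollary 3.1.1 (Covariate Effects and Curvature).** *Under the conditions of Theorem 3.1, let $d/\log n\to\infty$ and $B\to\infty$ with $B\le n$. Let $T$ be a coordinate of $\gamma$ in any of the three models, or the curvature in (c). Then $(\hat T-T(\theta^*))/\hat\sigma\to\mathcal N(0,1)$ in distribution. The variance estimate $\hat\sigma^2$ is asymptotic to the Cramér–Rao bound, which is of order $1/(nd)$.*

**Corollary 3.1.2 (Network-Assisted Regression).** *Let each node also carry an outcome $y_i$ and a treatment $\xi_i$, with $(y_i,\xi_i,t_i,\phi_i^*)$ bounded and i.i.d. Given these variables, let the network follow model (a) or (b), with the conditions of Theorem 3.1 holding almost surely. Let $T(\theta)$ be the coefficient of $\xi_i$ in the least squares regression of $y_i$ on $(1,\xi_i,z_i)$, whose population design matrix is assumed nonsingular. If $d/\log n\to\infty$, then*
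$$\sqrt n\{\hat T-T(\theta^*)\}\to0\quad\text{in probability}.$$

This follows by applying (5) conditionally on the node variables. Thus $\hat T$ has the same limit law as the regression that observes the latent positions. By Theorem 2.2 and invariance, the usual sandwich variance computed from $\hat\theta$ is consistent.

### 3.2 Results for Networks of Sublogarithmic Degree

Consider model (a) without edge covariates, and let attributes $t_i\in\mathcal T$ be observed. Fix a compactly supported law $F$ of $(t,z,\alpha)$, and let
$$T=H\Big(\frac1n\sum_if(t_i,\phi_i)\Big),\qquad f(t,z,\alpha)=f_1(t,z)+\alpha f_2(t).$$
Here $f_1,f_2$ are continuous and vector-valued, and $H$ is continuously differentiable near $Ff=\int f\,dF$. Up to a constant, the influence function of $T$ is $\chi=\partial H(Ff)^\top f$.

**Theorem 3.2 (No Polynomial Rate).** *Suppose that $\chi(t,\phi)$ is not a function of $t$ alone. For every $\varepsilon>0$ there is $c>0$ such that the following holds when $d\le c\log n$. For any sequence of possibly randomized estimators $\hat T$, there are uniformly bounded configurations $(t_i,\phi_i^*)_{i\le n}$ whose empirical laws converge to $F$ and for which*
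$$\liminf_{n\to\infty}P\big(|\hat T-T(\theta^*)|\ge n^{-\varepsilon}\big)\ge\tfrac12 .$$

If $z$ has nonsingular covariance under $F$, these configurations satisfy Assumptions I–V. The theorem applies, for example, to:

- the total variance $n^{-1}\sum_i|z_i-\bar z|^2$;
- the mean degree parameter after centering the positions, $\bar\alpha+|\bar z|^2/2$;
- the regression coefficient of Corollary 3.1.2, with $t=(y,\xi)$, whenever $z$ has a nonzero coefficient in the population regression.

Each of these has error $O_p((nd)^{-1/2})$ when $d\gg\log n$, and admits no polynomial rate when $d\ll\log n$. The proof uses priors with matched moments, following Lepski, Nemirovski and Spokoiny (1999) and Wu and Yang (2019).

## 4. Discussion

Once degrees exceed the order $\log n$, the $n$ unknown positions affect inference only through the usual information bound. Below that order, even simple summaries of the positions cannot be estimated at a polynomial rate.

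The results have limits. Theorem 3.2 shows that the degree condition is sharp in order for the class of regular targets, but not for each member. In particular, it does not cover $\gamma$ or the curvature, which may be estimable at lower degrees. We assume bounded parameters, independent edges and a correctly specified kernel and dimension. The pilot of Theorem 2.1 establishes polynomial complexity but has large constants, and we have not studied finite-sample performance. Since Theorem 2.3 accepts any pilot, a useful next step is to prove the required uniform consistency for gradient methods.

## Supplementary Material

We use two standard inequalities.

*Bernstein's inequality* (Tropp, 2012, Theorem 6.2). Let $Z_e$ be independent, centered, symmetric $m\times m$ random matrices with $\mathbb EZ_e^k\preceq\frac{k!}2s^{k-2}\Sigma_e$ for $k\ge2$, and put $v=\|\sum_e\Sigma_e\|$. Then
$$P\Big\{\lambda_{\max}\Big(\sum_eZ_e\Big)\ge x\Big\}\le m\exp\{-x^2/(2v+2sx)\}.$$
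We always apply it to both signs. For scalars, integration bounds the $L^k$ norm of the sum by $C(\sqrt{kv}+ks)$.

*The Efron–Stein inequality* (Boucheron, Lugosi and Massart, 2013, Theorem 3.1). If $f$ is a function of independent variables and $f_e$ does not involve variable $e$, then $\mathbb E|f-\mathbb Ef|^2\le\sum_e\mathbb E|f-f_e|^2$.

### A. Proof of Theorem 2.1

The first stage uses the low-rank enumeration idea of Frieze and Kannan (1999); see Coja-Oghlan, Cooper and Frieze (2010) for sparse matrices. The second is a nodewise refinement of the kind used by Gao et al. (2017).

Let $\tau=\sqrt{\log n/d}$, so that $\tau\le e^{-1/(2\eta)}$. Put each dyad in $\mathcal E_1$ independently with probability $\tau$, and each remaining dyad in $\mathcal E_2$ with probability $\tau$. Let $\mathcal E_0=\mathcal E_1\cup\mathcal E_2$. Since $\tau n\ge\sqrt n$, with probability tending to one every node lies in at most $3\tau n$ dyads of $\mathcal E_0$.

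**First stage.** The variables $U_e=A_e1\{e\in\mathcal E_1\}/(\tau\rho)$ are independent. They have mean $m_e(\theta^*)$ and satisfy $\mathbb E|U_e|^k\le k!M^k(\tau\rho)^{1-k}$. The criterion
$$Q(\theta)=N^{-1}\sum_e\{m_e(\theta)^2-2U_em_e(\theta)\}$$
has expectation $D(\theta)$ plus a constant. Restrict $\beta$ and each $\phi_i$ to $\eta$-nets of the balls of radius $M_0$. The net for $\phi_i$ has $\ell\le(C/\eta)^p$ points.

Fix $\beta$ in its net. Encode an assignment of net points to nodes by $x\in\{0,1\}^{n\ell}$, so that $|x|^2=n$. Then $Q=x^\top Hx/n$. Here $H$ is symmetric with zero diagonal blocks, and its $(i,j)$ block lists $(m_{ij}^2-2U_{ij}m_{ij})/(n-1)$ over pairs of net points.

We have $\|\mathbb EH\|_F\le C\ell$ and $H-\mathbb EH=\sum_e(U_e-\mathbb EU_e)H_e$. The nonrandom matrix $H_e$ has norm at most $C\ell/n$ and is supported on the blocks of the two nodes of $e$. Bernstein's inequality applies with $v=C\ell^2/(\tau d)$ and $s=C\ell/(\tau d)$. With probability tending to one, simultaneously over the net for $\beta$,
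$$\|H-\mathbb EH\|\le C\ell\sqrt\tau\le\eta .$$
Hence $|Q-\mathbb EQ|\le\eta$ on the nets. By Weyl's inequality, $H$ has $k\le C\ell^2/\eta^2$ eigenvalues of modulus greater than $2\eta$. Let the columns of $E$ be the corresponding orthonormal eigenvectors. If two assignments satisfy $|E^\top(x-x')|\le\sqrt n\,\eta/\ell$, their values of $Q$ differ by at most $4\eta+2\|H\|\eta/\ell\le C\eta$.

Cover $[-\sqrt n,\sqrt n]^k$ by cubes of diameter $\sqrt n\,\eta/(2\ell)$. Their number is $\exp\{(\log\log n)^{O(1)}\}=n^{o(1)}$. (The algorithm stops if $k>\ell^2/\eta^3$, which does not happen on our event.) For each cube, consider the polytope of $x\ge0$ with unit sum at every node and with $E^\top x$ in the cube. If it is nonempty, find a vertex by linear programming.

A vertex has at most $n+k$ nonzero entries, so at most $k$ nodes are fractional. Rounding these nodes moves $x$ by at most $\sqrt{2k}\le\sqrt n\,\eta/(2\ell)$. Among all rounded vertices and all $\beta$, choose the candidate $\check\theta$ with the smallest $Q$. Its value is within $C\eta$ of the minimum over the nets. Comparison with the net point nearest to $\theta^*$ gives $D(\check\theta)\le C\eta$. By V(i), $\|\check\theta-\theta^\circ\|_2\le C\sqrt\eta$ for some $\theta^\circ\in\mathcal O$.

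**Second stage.** Put $U_e'=A_e1\{e\in\mathcal E_2\}/(\tau\rho)$ and $\tilde\beta=\check\beta$. Let $\tilde\phi_i$ minimize
$$\frac1n\sum_{j:\{i,j\}\notin\mathcal E_1}\{m_{ij}(\check\beta,\phi,\check\phi_j)^2-2U'_{ij}m_{ij}(\check\beta,\phi,\check\phi_j)\}$$
over an $\eta$-net of $|\phi|\le M_1$. Condition on the first stage. By Bernstein's inequality, with probability tending to one, all these criteria are within $C\sqrt\tau$ of their means. Up to a constant and an error $O(\tau)$, the mean is
$$n^{-1}\sum_{j\ne i}\{m_{ij}(\check\beta,\phi,\check\phi_j)-m_{ij}(\theta^\circ)\}^2.$$
Replacing $(\check\beta,\check\phi_j)$ by $(\beta^\circ,\phi_j^\circ)$ changes the square root of this expression by at most $C\sqrt\eta$. The expression is therefore at most $C\eta$ at the net point nearest to $\phi_i^\circ$, and hence also at $\tilde\phi_i$. Assumption V(ii) and the Cauchy–Schwarz inequality give $\max_i|\tilde\phi_i-\phi_i^\circ|\le C\sqrt\eta$. Finally, $\eta^{1/3}\ge\max(C\sqrt\eta,3\tau)$ for large $n$. ∎

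### B. Proofs of Theorems 2.2 and 2.3

Until the last step, we condition on the pilot and work on the event in its definition. All bounds are uniform on this event. The $Y_e$, $e\in\mathcal E$, are independent, and with $\Delta=\mathbb EY$,
$$|\Delta_e|\le C\rho\epsilon,\qquad\mathbb E|Y_e|^k\le k!C^k\rho.\tag{6}$$
Define the seminorm $\|y\|_*=\|Wy\|_\infty$. For $e=\{i,j\}$, the vector $w_e$ is supported on blocks $0,i,j$, and
$$|w_{e,0}|\le\frac C{nd},\qquad|w_{e,i}|+|w_{e,j}|\le\frac Cd,\qquad\|y\|_*\le\frac C\rho\max_e|y_e|.\tag{7}$$

#### B.1 The refitting map

For $e\in\mathcal E$ and $\|h\|_\infty<\delta$, the Schwarz lemma gives
$$|\partial m_e(\tilde\theta+h)-\partial m_e(\tilde\theta)|\le C\|h\|_\infty/\delta.\tag{8}$$
A dyad outside $\mathcal E$ is in $\mathcal E_0$ or has $s_e(\theta^\circ)\le\delta+C\epsilon$. Every node therefore lies in $o(n)$ such dyads. With $|h|_e=|h_0|+|h_i|+|h_j|$, it follows that
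$$N^{-1}\sum_e|h|_e^2\le C\|h\|_2^2,\qquad N^{-1}\sum_{e\notin\mathcal E}|h|_e^2\le o(1)\|h\|_2^2.\tag{9}$$
The operator $\tilde J$ is $J_{\tilde\theta}$ with the sum restricted to $\mathcal E$. Compare quadratic forms using (8), (9), $\epsilon/\delta\to0$, and the Lipschitz continuity of $v_e$ and $V_l$. This yields
$$\|\tilde J-J_{\theta^\circ}\|_{2\to2}=o(1),\qquad\tilde J\succeq1/(2M).\tag{10}$$

**Lemma B.1.** *There is $R=c\delta$ such that, for $\|y\|_*<R$, iteration (3) converges geometrically, $h(y)$ is holomorphic, and $\|h(y)\|_\infty<\delta$. On this domain:*

*(i) $\|h(y)-h(y')\|_s\le C\|W(y-y')\|_s$ for $s=2,\infty$.*

*(ii) $|[\partial h/\partial y_e]_l|\le C\{|w_{e,l}|+1/(nd)\}$ for $0\le l\le n$.*

*(iii) $\tilde\theta+h(\Delta)=g\theta^*$ for some $g\in G$.*

*Proof.* For an operator $H$, let $\|H\|_\diamond$ be the least constant such that
$$|(Hx)_i|\le\|H\|_\diamond(|x_i|+\|x\|_1)\quad\text{for all $i$ and all complex $x$}.$$
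Since $\sum_i\nu_i=2$, we have $\|Hx\|_s\le3\|H\|_\diamond\|x\|_s$ for $s=1,2,\infty$, and $\|HH'\|_\diamond\le4\|H\|_\diamond\|H'\|_\diamond$.

Split $\tilde J=J_1+J_2$ into its block-diagonal and off-diagonal parts. By (10), the blocks of $J_1^{-1}$ are bounded. The $(i,l)$ block of $J_2$ has norm at most $C\nu_l$, so $\|J_2x\|_\infty\le C\|x\|_1$. Let $u=\tilde J^{-1}x$. The identity $u=J_1^{-1}x-\tilde J^{-1}J_2J_1^{-1}x$ and (10) give $\|u\|_1\le C\|x\|_1$. The identity $u=J_1^{-1}(x-J_2u)$ then gives $\|\tilde J^{-1}\|_\diamond\le C$.

By (7) and (8), $\|S'(h)-\tilde J\|_\diamond\le C\|h\|_\infty/\delta$. For a small constant $c_1<1$, we thus have
$$\|I-\tilde J^{-1}S'(h)\|_\diamond\le1/8\quad\text{on the ball }\|h\|_\infty\le c_1\delta.$$
On this ball, the map in (3) is a $3/8$-contraction for both $\|\cdot\|_2$ and $\|\cdot\|_\infty$. It maps the ball into itself if $\|y\|_*<c\delta$ with $c$ small. The iterates are holomorphic in $y$ and converge uniformly to the unique solution in the ball. This proves the first assertions and (i).

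A Neumann series gives $\|S'(h)^{-1}\|_\diamond\le C$. Since $\partial h/\partial y_e=S'(h)^{-1}w_e$ and $\|w_e\|_1\le C/(nd)$, part (ii) follows.

For (iii), note that $\mathcal I V_l=0$. Assumption IV therefore shows that the Gram matrix of the $V_l(\theta^\circ)$ is at least $1/M$. Consider the map $u\mapsto(\langle V_l(\tilde\theta),g_u\theta^\circ-\tilde\theta\rangle)_l$ in fixed dimension. At zero, its value is $O(\epsilon)$ and its Jacobian is within $O(\epsilon)$ of that Gram matrix. Its second derivatives are bounded near zero. By the inverse function theorem, it has a zero with $|u|\le C\epsilon$.

Put $h^\dagger=g_u\theta^\circ-\tilde\theta$. Then $\mathcal P_{\tilde\theta}h^\dagger=0$, and invariance of $m_e$ gives $S(h^\dagger)=W\Delta$. Both $\|h^\dagger\|_\infty$ and $\|\Delta\|_*$ are $O(\epsilon)=o(\delta)$. Uniqueness gives $h(\Delta)=h^\dagger$. ∎

**Proof of Theorem 2.2.** By (6) and (7), each coordinate of $W(Y-\Delta)$ satisfies Bernstein's condition with $v,s\le C/d$. Hence $\|Y-\Delta\|_*=O_p(\sqrt{\log n/d})$ and $\mathbb E\|W(Y-\Delta)\|_2^2\le C/d$. In particular, $\|Y\|_*<R$ with probability tending to one. Apply parts (i) and (iii) of Lemma B.1. ∎

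#### B.2 Proof of Theorem 2.3

Write $\partial_e=\partial/\partial y_e$. By Lemma B.1, $\Psi$ is holomorphic on $\|y\|_*<R$ and $\Psi(\Delta)=T(\theta^*)$. On that domain, $|\Psi-\Psi(0)|\le\|a\|_1$. Since $\partial_e\Psi=\langle\nabla T,\partial_eh\rangle$, we also have
$$|\partial_e\Psi|\le b_e:=\frac{C(a_i+a_j+\|a\|_1)}{nd},\qquad\rho\sum_eb_e^2\le C\bar\sigma^2.\tag{11}$$
Expand $\Psi=\sum_{k\ge0}\Psi_k$ in homogeneous polynomials. Cauchy's estimate along complex lines gives, for $k\ge1$ and **every** $y\in\mathbb C^{\mathcal E}$,
$$|\Psi_k(y)|\le\|a\|_1(\|y\|_*/R)^k,\qquad|\partial_e\Psi_k(y)|\le b_e(\|y\|_*/R)^{k-1}.\tag{12}$$
Recall that $\epsilon/R\to0$. Let $K=\lceil2\log n\rceil$. Let $\zeta=\omega\circ Y$ be one replicate, and let $\zeta^{-e}$ be $\zeta$ with coordinate $e$ set to zero.

*Step 1: truncation.* The $\zeta_e$ are independent, have mean $\Delta_e$, and satisfy the moment bound in (6). Apply Bernstein's moment bound to the real and imaginary parts of the $O(n)$ coordinates of $W\zeta$. Since $n^{1/(2K)}\le C$ and $K/d\le C\epsilon^2$,
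$$\big(\mathbb E\|\zeta\|_*^{2K}\big)^{1/(2K)}\le C\big(\epsilon+\sqrt{K/d}+K/d\big)\le C\epsilon.\tag{13}$$
The same bound holds for every $\zeta^{-e}$. Markov's inequality gives $P(\|\zeta\|_*>R/3)\le n^{-4}$ for large $n$. With probability tending to one, all $B$ replicates therefore lie in $\|y\|_*\le R/3$. On that set, (12) and $\bar\sigma\ge\|a\|_2/n$ give
$$\Big|\Psi-\sum_{k\le K}\Psi_k\Big|\le\|a\|_13^{-K}=o(\bar\sigma).\tag{14}$$

*Step 2: the mean.* By (4), a monomial with a repeated dyad has mean zero both at $\zeta$ and at $\omega\circ\Delta$. Every other monomial has the same mean at both. Also $\|\omega\circ\Delta\|_*\le C\epsilon$ always. Thus, by (14),
$$\sum_{k\le K}\mathbb E\Psi_k(\zeta)=\mathbb E\Psi(\omega\circ\Delta)+o(\bar\sigma).$$
On $\|y\|_*\le R/3$, coordinate $e$ can move by $cRd$ without leaving the domain, by (7). Cauchy's estimate gives $|\partial_e^2\Psi|\le Cb_e/(Rd)$ there.

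Now replace the $\omega_e$ in $\mathbb E\Psi(\omega\circ\Delta)$ by $1$, one at a time. All intermediate points have seminorm $O(\epsilon)$. In each replacement, the linear Taylor term has mean zero because $\mathbb E(\omega_e-1)=0$. Therefore
$$|\mathbb E\Psi(\omega\circ\Delta)-\Psi(\Delta)|\le\frac{C\rho^2\epsilon^2}{Rd}\sum_eb_e\le\frac{C\rho^2\epsilon^2}{Rd}\cdot\frac{n\bar\sigma}{\sqrt\rho}=\frac{C\epsilon^2\sqrt\rho}{R}\,\bar\sigma=o(\bar\sigma).$$
Hence $\sum_{k\le K}\mathbb E\Psi_k(\zeta)=T(\theta^*)+o(\bar\sigma)$.

*Step 3: the nonlinear terms.* Let $2\le k\le K$. By (7) and (12),
$$|\Psi_k(\zeta)-\Psi_k(\zeta^{-e})|\le b_e|\zeta_e|\,R^{1-k}\big(\|\zeta^{-e}\|_*+C|\zeta_e|/d\big)^{k-1}.$$
Independence and (13) give $\mathbb E|\zeta_e|^2\|\zeta^{-e}\|_*^{2k-2}\le\rho(C\epsilon)^{2k-2}$. Moreover,
$$d^{2-2k}\,\mathbb E|\zeta_e|^{2k}\le\rho\,(2k)!\,C^{2k}d^{2-2k}\le\rho(CK/d)^{2k-2}\le\rho(C\epsilon)^{2k-2}.$$
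The constants do not depend on $k$. By the Efron–Stein inequality and (11),
$$\Big\|\sum_{k=2}^K\{\Psi_k(\zeta)-\mathbb E\Psi_k(\zeta)\}\Big\|_{L^2}\le C\bar\sigma\sum_{k=2}^K(C\epsilon/R)^{k-1}=o(\bar\sigma).$$
The triangle inequality gives the same bound for the average over replicates. Steps 1–3 show that
$$\hat T-T(\theta^*)=\sum_{e\in\mathcal E}\tilde\psi_e(\bar\omega_eY_e-\Delta_e)+o_p(\bar\sigma),\qquad\tilde\psi_e=\partial_e\Psi(0)=\langle w_e,\tilde J^{-1}\nabla T(\tilde\theta)\rangle .$$

*Step 4: the linear term.* We have
$$\bar\omega_eY_e-\Delta_e=\bar\omega_e(A_e-\mathbb EA_e)+(\bar\omega_e-1)\Delta_e.$$
The last term contributes a centered sum with variance at most $\sum_eb_e^2\Delta_e^2=o(\bar\sigma^2)$.

Put $u=J_{\theta^\circ}^{-1}\nabla T(\theta^\circ)$ and $\tilde u=\tilde J^{-1}\nabla T(\tilde\theta)$. The Schwarz lemma gives $\|\nabla T(\tilde\theta)-\nabla T(\theta^\circ)\|_2\le C\epsilon\|a\|_2$. By (10),
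$$\|u\|_2\le C\|a\|_2,\qquad\|\tilde u-u\|_2=o(\|a\|_2),\qquad\hat\sigma^2-\sigma^2=o(\bar\sigma^2).$$
Evaluate $\psi_e$ at the version $\theta^\circ$. Then $|\psi_e|\le C|u|_e/(nd)$. For $e\in\mathcal E$, (8) gives $|\tilde\psi_e-\psi_e|\le C\{|\tilde u-u|_e+o(1)|u|_e\}/(nd)$. By (9),
$$\rho\sum_{e\in\mathcal E}(\tilde\psi_e-\psi_e)^2+\rho\sum_{e\notin\mathcal E}\psi_e^2=o(\bar\sigma^2).$$
We may therefore replace $\tilde\psi_e$ by $\psi_e$ and extend the sum to all $e\notin\mathcal E_0$. For the remaining dyads, condition on $\mathcal E_0$ alone, which is independent of $A$. Their sum is centered. When each node lies in at most $\epsilon n$ of them, its variance is $o(\bar\sigma^2)$, by the same counting as in (9). Since $\sigma\le C\bar\sigma$, this proves (5).

*Step 5: the limit.* The terms in (5) are independent and centered, with total variance $(1+1/B)\sigma^2$. Since $J_{\theta^*}\preceq C$, nondegeneracy gives $\sigma\ge c\bar\sigma$. Also
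$$\max_e|\psi_e|\le C\sqrt n\,\|u\|_2/(nd)\le C\bar\sigma/\sqrt d.$$
The third absolute moments therefore sum to at most $C\rho\sum_e|\psi_e|^3\le C\sigma^3/\sqrt d$. Lyapunov's theorem and Slutsky's lemma finish the proof. ∎

Stopping (3) after $\lceil3\log n\rceil$ iterations changes $\hat T$ by at most $\|a\|_1n^{-2}=o(\bar\sigma)$. This justifies the count in Remark 2.1.

### C. Proof of Theorem 3.1

#### C.1 Assumptions I–III

Put $\pi_e=\gamma^\top X_e+\kappa_e$. Then $m_e=e^{\pi_e}/(1+\rho e^{\pi_e})$ and $v_e=e^{\pi_e}/(1+\rho e^{\pi_e})^2$. Uniformly in $\rho$, the map $\pi_e\mapsto m_e$ is bi-Lipschitz on bounded intervals. It is also holomorphic, with bounded derivative, on bounded parts of the strip $|\operatorname{Im}\pi_e|<1$. Assumption I follows, and we may check the others with $\pi_e$ in place of $m_e$.

Let $G$ be the isometry group of $\mathbb R^r$ or $\mathbb H^r$. In (a), put $\alpha^+=\alpha+|z|^2/2$, so that
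$$\kappa_{ij}=\alpha_i^++\alpha_j^+-|z_i-z_j|^2/2.$$
There $G$ moves $z$ and fixes $\alpha^+$. In (b), put $\lambda=0$. Take the compact set
$$G_0=\{g:|g\phi|\le3M_0\text{ for some }|\phi|\le M_0\},$$
and choose $M_1$ accordingly. If $\|\theta\|_\infty\le M_0$, comparison with the identity shows that $\min_{g\in G}\|\theta-g\theta^*\|_2$ is attained in $G_0$.

In (a), Assumption III holds with $s_e$ a small constant. In (b) and (c), the function $\operatorname{dist}^2(z,z')$ is real analytic and comparable to $|z-z'|^2$ on compact sets, and its gradient vanishes on the diagonal. On a complex ball of radius $c|z-z'|$ about $(z,z')$, its gradient is therefore $O(|z-z'|)$. For small $c$, its real part stays above a constant times $|z-z'|^2$. Its square root is thus holomorphic there, with bounded gradient. Take $s_{ij}=c|z_i-z_j|$. The last part of III holds because the positions are distinct and their limiting law has no atoms.

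#### C.2 Rigidity of the limiting model

We use two classical facts about a subset of $\mathbb R^r$ or $\mathbb H^r$ that lies in no hyperplane. A distance-preserving map on it extends to a unique isometry. An assignment of velocities that preserves all distances to first order extends to a unique infinitesimal isometry, that is, a linear combination of the generators $V_l$.

Call a pair $(\phi_1,\phi_2)$ *smooth* if $\kappa$ is differentiable there. This means every pair in (a), and every distinct pair in (b) and (c). Subscripts 1 and 2 below denote generic points.

**(R0)** *If $\kappa(\phi,\cdot)=\kappa(\phi',\cdot)$ on $\mathcal S$, then $\phi=\phi'$. For each $\phi$, the vectors $\partial_\phi\kappa(\phi,\phi_2)$, over smooth pairs with $\phi_2\in\mathcal S$, span $\mathbb R^p$.*

In (a), this holds because the vectors $(z,1)$ span. In (b) and (c), a bisector has empty interior, and the directions from a point to an open set span.

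**(R1)** *Let $\Gamma$ be a set of triples $(t,\phi,\phi')$ that projects onto $\mathcal T\times\mathcal S$. Suppose that, on $\Gamma\times\Gamma$, the value of $\pi$ is the same under $(\beta,\phi)$ and $(\beta',\phi')$. Then $\beta=\beta'$, and $\phi'=g\phi$ on $\Gamma$ for a single $g\in G$.*

*Proof for (a).* Put $k(t_1,t_2)=(\gamma-\gamma')^\top x(t_1,t_2)$. Pairing a point with itself gives $\alpha'^+=\alpha^++k(t,t)/2$. Hence
$$|z_1'-z_2'|^2-|z_1-z_2|^2=k(t_1,t_1)+k(t_2,t_2)-2k(t_1,t_2).$$
Taking $t_1=t_2=t$ shows that $z'=g_tz$ for an isometry $g_t$. For general $t_1,t_2$, the left side is affine in $z_1$ with slope $2(z_2-g_{t_1}^{-1}g_{t_2}z_2)$. This slope must vanish, so all $g_t$ agree. Then $k$ is additive, which forces $\gamma=\gamma'$ and $\alpha'^+=\alpha^+$.

*Proof for (b) and (c).* Include $b-b'$ in $k$, so that
$$k(t_1,t_2)=e^\lambda\operatorname{dist}(z_1,z_2)-e^{\lambda'}\operatorname{dist}(z_1',z_2').$$
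Pairing a point with itself gives $k(t,t)=0$. For fixed $t$, the map $z\mapsto z'$ therefore multiplies all distances by $c_*=e^{\lambda-\lambda'}$. In particular, it preserves midpoints.

In $\mathbb H^r$, an equilateral triangle of side $2s$ has median
$$f(s)=\operatorname{arccosh}(\cosh2s/\cosh s)=\sqrt3\,s-s^3/(2\sqrt3)+O(s^5).$$
Small triangles in the interior of $\mathcal S$ give $f(c_*s)=c_*f(s)$, so $c_*=1$. In both models, then, $z'=g_tz$ for an isometry $g_t$.

Fix $z_2$ in the interior of $\mathcal S$. The function $\operatorname{dist}(\cdot,z_2)$ is not differentiable at $z_2$, so neither is $\operatorname{dist}(g_{t_1}\cdot,g_{t_2}z_2)$. This forces $g_{t_1}z_2=g_{t_2}z_2$. All $g_t$ therefore agree and $k\equiv0$. Constants are additive, so $\gamma=\gamma'$ and $b=b'$. ∎

**(R2)** *Let $\Gamma$ be a closed set of triples $(t,\phi,\dot\phi)$ whose projection is a dense subset of $\mathcal T\times\mathcal S$. Suppose that the derivative of $\pi$ in direction $(\dot\beta,\dot\phi_1,\dot\phi_2)$ vanishes at all smooth pairs from $\Gamma$. Then $\dot\beta=0$, and $\dot\phi$ is given by a single infinitesimal isometry.*

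*Proof.* Fix a point of $\mathcal T\times\mathcal S$. By (R0) and density, there are $p$ points of $\Gamma$ whose equations form a nonsingular linear system for $\dot\phi$ near that point. Since $\Gamma$ is closed, it is the graph of a continuous function on all of $\mathcal T\times\mathcal S$. Fixing a smooth pair $(\phi_1,\phi_2)$ and varying $(t_1,t_2)$ shows that $\dot\gamma^\top x$ is additive. Hence $\dot\gamma=0$, and the linear system shows that $\dot\phi$ does not depend on $t$.

In (a), pairing a point with itself gives $\dot\alpha^+=0$. Distances are then preserved to first order.

In (b) and (c), the first variation of a distance $s>0$ equals $e^{-\lambda}\dot b-\dot\lambda s$. First variations add along three points of a geodesic, so $\dot b=0$.

In (c), take an equilateral triangle and its center inside $\mathcal S$. Let the triangle have circumradius $s$, side $2s'$ and vertex angle $2\vartheta$. Then $s'<s$ and $\cos\vartheta=\tanh s'/\tanh s$. At each vertex, the two unit side directions sum to $2\cos\vartheta$ times the unit direction to the center. At the center, the three unit directions sum to zero. The total variation of the three sides is thus $2\cos\vartheta$ times that of the three radii. This reads $\dot\lambda s'=\dot\lambda s\cos\vartheta$. Since $s/\tanh s$ is strictly increasing, $\dot\lambda=0$.

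In every case, distances are preserved to first order, and the second classical fact applies. ∎

#### C.3 Assumptions IV and V

Each argument below is by contradiction along a subsequence. By compactness, we may assume that $\beta^*$ and the elements of $G_0$ defining the versions converge. The empirical law of the versions then converges to an image of $F$, which satisfies the same hypotheses.

*Assumption V(ii).* We prove it for $|\phi|\le M_1+1$. Suppose that the average on its right side, divided by $|\phi-\phi_i|$, tends to zero. We may assume that $\phi$, $\phi_i$ and the unit direction between them converge. The difference quotients converge locally uniformly at smooth pairs, either to a difference quotient or to a directional derivative. By weak convergence, the limit vanishes on $\mathcal S$ wherever it is defined. This contradicts (R0).

*A local inequality.* We claim that there is $c>0$ such that, for large $n$,
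$$D(\theta+h)\ge c\|h\|_2^2\tag{15}$$
whenever $\theta\in\mathcal O$, $\theta+h\in\Xi$, $\|h\|_2\le c$ and $h$ is orthogonal to all $V_l(\theta)$.

Otherwise, there are such $h$ with $\|h\|_2\to0$ and $D(\theta+h)/\|h\|_2^2\to0$. The empirical laws of $(t_i,\phi_i,h_i/\|h\|_2)$ have bounded second moments. Along a subsequence, they converge weakly and with first moments, and $h_0/\|h\|_2\to\dot\beta$. The difference quotients of $\pi$ converge uniformly on compact sets of smooth pairs. The support of the limit law therefore satisfies the hypothesis of (R2).

Thus $\dot\beta=0$ and the limiting velocity is an infinitesimal isometry. It is also orthogonal to all infinitesimal isometries, so it vanishes. Consequently $\|h\|_1=o(\|h\|_2)$. On the other hand, V(ii) and Lipschitz continuity give
$$|h_i|\le\frac Cn\sum_{j\ne i}|m_{ij}(\theta+h)-m_{ij}(\theta)|+C\|h\|_1 .$$
Square, average, and use $|h_0|\le\|h\|_1$. This gives $\|h\|_2^2\le CD(\theta+h)+C\|h\|_1^2=o(\|h\|_2^2)$, a contradiction.

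*Assumption IV.* At fixed $n$, let $h\to0$ along a ray in (15). This gives $\langle h,\mathcal I_\theta h\rangle\ge c\|h\|_2^2$ for $h$ orthogonal to the $V_l$. No nonzero infinitesimal isometry vanishes on $\mathcal S$, so the Gram matrix of the $V_l$ is uniformly positive definite. Together these facts prove IV.

*Assumption V(i).* Let $g\theta^*\in\mathcal O$ minimize the distance to $\theta$ over $g\in G$. Then $h=\theta-g\theta^*$ is orthogonal to the $V_l(g\theta^*)$. If $\|h\|_2\le c$, use (15).

It remains to exclude $D(\theta)\to0$ with $\|h\|_2>c$. In that case, pass to a limit of $\beta$ and of the empirical laws of $(t_i,\phi_i^*,\phi_i)$. By continuity, the support of the limit satisfies the hypothesis of (R1). Thus $\|\theta-g'\theta^*\|_2\to0$ for some fixed $g'$, a contradiction. ∎

### D. Proof of Theorem 3.2

We may assume $\varepsilon<1/2$. Choose $t_0,\phi',\phi''$ with $\chi(t_0,\phi')\ne\chi(t_0,\phi'')$. For $x\in[1,2]$, obtain $\phi'_x$ and $\phi_x''$ by adding $\log x$ to the $\alpha$-coordinate. Let $L=\lceil\varepsilon\log n/4\rceil$ and $x_l=1+l/L$. Define the signed measure
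$$\mu=2^{-L}\sum_{l=0}^L(-1)^l\binom Ll\frac1{x_l}\big\{\delta_{(t_0,\phi'_{x_l})}-\delta_{(t_0,\phi''_{x_l})}\big\}.$$
Its positive and negative parts $\mu_\pm$ have a common mass $m\le1$. Put
$$F_\pm=(1-m/\log n)F+\mu_\pm/\log n .$$
Under the two priors, the pairs $(t_i,\phi_i)$ are i.i.d. from $F_+$ and from $F_-$, respectively.

*The targets are separated.* The difference $f(t_0,\phi'_x)-f(t_0,\phi''_x)$ does not depend on $x$. Also,
$$\Lambda_L:=2^{-L}\sum_{l=0}^L(-1)^l\binom Ll\frac L{L+l}=2^{-L}\binom{2L}L^{-1}\ge8^{-L}\ge n^{-0.6\varepsilon}$$
for large $n$. By the mean value theorem,
$$H(F_+f)-H(F_-f)=\{\chi(t_0,\phi')-\chi(t_0,\phi'')+o(1)\}\,\Lambda_L/\log n .$$
Its modulus eventually exceeds $4n^{-\varepsilon}$. Under each prior, $T=H(F_\pm f)+O_p(n^{-1/2})$, and the empirical law converges to $F$ in probability.

*The data are indistinguishable.* Switch the nodes from $F_-$ to $F_+$ one at a time. When switching node $i$, condition on all other $(t_j,\phi_j)$. Edges not incident to $i$ are unaffected, and are independent of $t_i$ and of row $i$ of $A$. If $\phi_i=\phi'_x$, that row has mass function
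$$P'_x(u)=\prod_{j\ne i}\frac{(c_jx)^{u_j}}{1+c_jx},\qquad u\in\{0,1\}^{n-1},\quad0<c_j\le C\rho .$$
Define $P''_x$ in the same way, and let $\Phi(x)=(P'_x-P''_x)/x$. The conditional total variation distance for this switch is at most
$$\Big\|\sum_{l=0}^L(-1)^l\binom Ll\Phi(x_l)\Big\|_{\ell^1}\le L^{-L}\sup_{x\in[1,2]}\|\Phi^{(L)}(x)\|_{\ell^1}.\tag{16}$$

Put $R_0=e^{12/\varepsilon}$. Since $\rho\to0$, for large $n$ the function $P'_x$ is holomorphic on $|x|<R_0+3$, and
$$\|P'_x\|_{\ell^1}\le\prod_j\frac{1+c_j|x|}{1-c_j|x|}\le e^{Cd|x|}.$$
The same holds for $P_x''$. Both $P'_0$ and $P''_0$ are the point mass at the empty row, so $\Phi$ is holomorphic at zero as well.

Apply Cauchy's estimate on circles of radius $R_0$ centered in $[1,2]$. On these circles, $1\le|x|\le2R_0$. The right side of (16) is therefore at most
$$2L^{-L}L!\,R_0^{-L}e^{2CdR_0}\le2n^{-3}e^{2CdR_0}.$$
With $c=1/(2CR_0)$ and $d\le c\log n$, this is at most $2n^{-2}$. Summing over the $n$ switches, the two laws of $(A,t_1,\dots,t_n)$ are within $2/n$ in total variation.

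*Conclusion.* Call a configuration typical for prior $\pm$ if $|T-H(F_\pm f)|\le n^{-\varepsilon}$ and its empirical law is within $\varrho_n$ of $F$ in the bounded Lipschitz metric. Let $\varrho_n\to0$ slowly enough that typical configurations have probability tending to one under each prior.

Test between the priors by choosing the value $H(F_\pm f)$ nearer to $\hat T$. The two error probabilities sum to at least $1-2/n$. At a typical configuration, an error implies $|\hat T-T|\ge n^{-\varepsilon}$. Hence some typical configuration satisfies $P(|\hat T-T|\ge n^{-\varepsilon})\ge1/2-o(1)$. ∎

## References

Athreya, A., et al. (2018). Statistical inference on random dot product graphs: a survey. *J. Mach. Learn. Res.* 18.

Bonhomme, S., Jochmans, K. and Weidner, M. (2024). A Neyman-orthogonalization approach to the incidental parameter problem in likelihood models. arXiv:2412.10304.

Boucheron, S., Lugosi, G. and Massart, P. (2013). *Concentration Inequalities.* Oxford Univ. Press.

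Chen, M., Fernández-Val, I. and Weidner, M. (2021). Nonlinear factor models for network and panel data. *J. Econometrics* 220.

Coja-Oghlan, A., Cooper, C. and Frieze, A. (2010). An efficient sparse regularity concept. *SIAM J. Discrete Math.* 23.

Dhaene, G. and Weidner, M. (2023). Approximate functional differencing. arXiv:2301.13736.

Frieze, A. and Kannan, R. (1999). Quick approximation to matrices and applications. *Combinatorica* 19.

Gao, C., Ma, Z., Zhang, A. Y. and Zhou, H. H. (2017). Achieving optimal misclassification proportion in stochastic block models. *J. Mach. Learn. Res.* 18.

Graham, B. S. (2017). An econometric model of network formation with degree heterogeneity. *Econometrica* 85.

Hoff, P. D., Raftery, A. E. and Handcock, M. S. (2002). Latent space approaches to social network analysis. *J. Amer. Statist. Assoc.* 97.

Koltchinskii, V. and Zhilova, M. (2021). Efficient estimation of smooth functionals in Gaussian shift models. *Ann. Inst. Henri Poincaré Probab. Stat.* 57.

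Krioukov, D., Papadopoulos, F., Kitsak, M., Vahdat, A. and Boguñá, M. (2010). Hyperbolic geometry of complex networks. *Phys. Rev. E* 82.

Lepski, O., Nemirovski, A. and Spokoiny, V. (1999). On estimation of the $L_r$ norm of a regression function. *Probab. Theory Related Fields* 113.

Li, J., Wu, S., Cui, C., Xu, G. and Zhu, J. (2023). Statistical inference on latent space models for network data. arXiv:2312.06605.

Li, J., Xu, G. and Zhu, J. (2023). Hyperbolic network latent space model with learnable curvature. arXiv:2312.05319.

Li, W., Chakraborty, N. and Lunde, R. (2025). Assumption-lean inference for network-linked data. arXiv:2510.00287.

Lubold, S., Chandrasekhar, A. G. and McCormick, T. H. (2023). Identifying the latent space geometry of network models through analysis of curvature. *J. R. Stat. Soc. Ser. B* 85.

Ma, Z., Ma, Z. and Yuan, H. (2020). Universal latent space model fitting for large networks with edge covariates. *J. Mach. Learn. Res.* 21.

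Nath, S., Warren, K. and Paul, S. (2022). Identifying peer influence in therapeutic communities adjusting for latent homophily. arXiv:2203.14223.

Neyman, J. and Scott, E. L. (1948). Consistent estimates based on partially consistent observations. *Econometrica* 16.

Novick, S. J. and Stefanski, L. A. (2002). Corrected score estimation via complex variable simulation extrapolation. *J. Amer. Statist. Assoc.* 97.

Robins, J., Li, L., Tchetgen, E. and van der Vaart, A. (2008). Higher order influence functions and minimax estimation of nonlinear functionals. *IMS Collections* 2.

Shalizi, C. R. and Asta, D. M. (2017). Consistency of maximum likelihood for continuous-space network models I. arXiv:1711.02123.

Stefanski, L. A. (1989). Unbiased estimation of a nonlinear function of a normal mean with application to measurement error models. *Comm. Statist. Theory Methods* 18.

Tian, Y., Sun, J. and He, Y. (2026). Bridging theory and practice: statistical inference for latent space models of networks. arXiv:2605.08677.

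Tropp, J. A. (2012). User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* 12.

Wu, C. F. J. (1986). Jackknife, bootstrap and other resampling methods in regression analysis. *Ann. Statist.* 14.

Wu, Y. and Yang, P. (2019). Chebyshev polynomials, moment matching, and optimal estimation of the unseen. *Ann. Statist.* 47.

Xie, F. and Xu, Y. (2023). Efficient estimation for random dot product graphs via a one-step procedure. *J. Amer. Statist. Assoc.* 118.

Yan, T., Jiang, B., Fienberg, S. E. and Leng, C. (2019). Statistical inference in a directed network model with covariates. *J. Amer. Statist. Assoc.* 114.

Zhang, J., Ye, S. and Huang, D. (2026). Linear regression with probabilistic networks for network-linked data. arXiv:2610.18937.
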